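# The Komlós–Major–Tusnády rate for strongly mixing sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the partial sums of a stationary, strongly mixing sequence in $\mathbb R^d$ can be approximated by a Brownian motion with almost sure error $o(n^{1/p})$, for every $p>2$, under the quantile condition proposed by Merlevède and Rio. This proves their conjecture, removes its logarithmic factor and its restriction to $p\le4$, and extends it to all dimensions. For bounded sequences with exponential decorrelation we obtain a polylogarithmic error. This applies to ergodic automorphisms of tori and nilmanifolds and to diagonal flows on compact homogeneous spaces.

## 1. Introduction

Let $(X_i)_{i\in\mathbb Z}$ be a strictly stationary, centered sequence in $\mathbb R^d$. Put
$$S_n=X_1+\dots+X_n,\qquad \gamma_k=\mathbb E[X_0X_k^{\mathsf T}],\qquad \Sigma=\sum_{k\in\mathbb Z}\gamma_k .$$
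Let $Q(u)=\inf\{x\ge0:\mathbb P(|X_0|>x)\le u\}$. The strong mixing coefficients are $\alpha(0)=1$ and, for $k\ge1$,
$$\alpha(k)=2\sup\{|\mathbb P(E\cap F)-\mathbb P(E)\mathbb P(F)|:\ E\in\sigma(X_i,i\le0),\ F\in\sigma(X_i,i\ge k)\}.$$
We consider the condition
$$\sum_{k\ge0}(k+1)^{p-2}\int_0^{\alpha(k)}Q^p(u)\,du<\infty. \tag{1}$$
For independent or finitely dependent sequences, (1) says that $\mathbb E|X_0|^p<\infty$. For bounded sequences it says that $\sum k^{p-2}\alpha(k)<\infty$.

### Previous results

For i.i.d. variables in $L^p$, $p>2$, one can couple $S_n$ with a Brownian motion with error $o(n^{1/p})$. This is due to Komlós, Major and Tusnády [14, 15], and to Einmahl [8] in $\mathbb R^d$. For general strongly mixing sequences, the best results I know are the following.

* Shao and Lu [20] obtained $n^{1/p}$ times a power of $\log n$, for $d=1$ and $2<p\le4$, under a condition stronger than (1).
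* Merlevède and Rio [16, Section 1] conjectured that (1) suffices for that result. They proved this for $p\le3$, with rate $n^{1/p}(\log n)^{1/2-1/p}$ when $p<3$.
* Dedecker, Merlevède and Rio [7] reached $p\le4$ for bounded real variables, again with logarithmic losses. Both [7] and [16] also allow weaker dependence coefficients.
* For vectors, the results of Gouëzel [10] and Hafouta [11] give at best $n^{1/4+\varepsilon}$.

Rates below $n^{1/4}$ have required additional structure: a representation by i.i.d. innovations [1, 4, 12], regeneration [17], or a Young tower [3]. For general ergodic toral automorphisms, the best rate I know is $n^{1/4}\log n$, due to Dedecker, Merlevède and Pène [5].

### New results

**Theorem 1.** *Let $d\ge1$ and $p>2$, and assume (1). Then the series $\Sigma$ converges absolutely. On an extension of the probability space there is a Brownian motion $B$ with covariance $\Sigma$, possibly degenerate, such that*
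$$S_n-B_n=o(n^{1/p})\quad\text{almost surely.}$$

The theorem is sharp in two senses. For i.i.d. variables, (1) is necessary, by the Borel–Cantelli lemma. For bounded variables, (1) cannot be weakened to $\alpha(k)=O(k^{1-p})$; see [6, Theorem 2.2] and [7, Section 3].

The second theorem does not require strong mixing.

**Theorem 2.** *Let $(X_i)$ be bounded. Suppose there are $C,c>0$ with the following property. If $l,L\ge1$, if $f:(\mathbb R^d)^l\to[-1,1]$ is $L$-Lipschitz in each argument, and if $F=f(X_{1-l},\dots,X_0)$, then*
$$|\operatorname{Cov}(F,X_i)|+|\operatorname{Cov}(F,X_iX_j^{\mathsf T})|\le C(lL)^Ce^{-ci}\qquad(1\le i\le j). \tag{2}$$
*If $\Sigma$ is nondegenerate, then on an extension there is a Brownian motion $B$ with covariance $\Sigma$ such that*
$$S_n-B_n=O\big((\log n)^{11/2}\big)\quad\text{almost surely.}$$

Condition (2) holds under exponential strong mixing. It also holds for martingale differences with constant conditional covariance. I do not claim that $11/2$ is optimal. Smaller powers are known in structured settings such as [17].

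Now let $M=G/H$, where $H$ is a cocompact lattice in a connected Lie group $G$, and equip $M$ with its Haar probability measure. An invertible measure-preserving map $T$ is *affine* if $T(gx)=\tau(g)T(x)$ for some automorphism $\tau$ of $G$. It is *exponentially mixing* if, for each Hölder exponent $\sigma$, there are $C,c>0$ with
$$|\operatorname{Cov}(\psi_1,\psi_2\circ T^i)|\le Ce^{-ci}\|\psi_1\|_{C^\sigma}\|\psi_2\|_{C^\sigma}.$$

**Corollary 3.** *Let $T$ be affine and exponentially mixing. Let $\varphi:M\to\mathbb R^d$ be Hölder and centered, with nondegenerate asymptotic covariance. Then the conclusion of Theorem 2 holds for $X_i=\varphi\circ T^i$.*

This covers all ergodic automorphisms of tori and compact nilmanifolds [9], and time-one maps of nontrivial diagonal flows on compact quotients of $SL_k(\mathbb R)$ [13].

### Method

Our argument resembles the scheme that Pène [18, Section 2.3], following Jan, uses for the multidimensional central limit theorem. It is a form of Lindeberg's method with three ingredients:

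1. The summands are replaced by Gaussian ones, one at a time.
2. Decorrelation across gaps cancels the errors of first and second order.
3. The Gaussian summands already inserted damp the error of third order.

Pène applies this to the characteristic function of a single sum. We work with couplings of whole paths. The damping then takes the following form: one increment followed by a Brownian motion can be made Gaussian while moving the path, $t$ steps later, by only about $1/t$. These displacements have a logarithmic sum.

The one-step coupling uses the innovations argument of filtering theory, applied to the observation process familiar from Eldan's stochastic localization. Dependence is handled by a mean corrector, in the spirit of Gordin's martingale approximation, together with a covariance corrector.

**Notation.** We write $|\cdot|$ for Euclidean and operator norms. A scalar added to a matrix means that multiple of the identity. Constants $C,c>0$ may change from line to line. A *standard pair* $(\xi,\beta)$ consists of a standard normal vector and an independent standard Brownian motion in $\mathbb R^d$. *Fresh randomness* means auxiliary variables independent of everything already given.

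## 2. Replacing one increment

**Lemma 4.** *Let $\mathcal G$ be a $\sigma$-field, $U$ a random vector with all moments finite, and $\beta$ a standard Brownian motion independent of $\mathcal G\vee\sigma(U)$. Let $K\ge1$, and set*
$$\mu=\mathbb E[U|\mathcal G],\qquad \Gamma=\operatorname{Cov}(U|\mathcal G),\qquad \rho=|U|+\mathbb E[|U|^3|\mathcal G]^{1/3}.$$
*There is a continuous process $(\Delta(t))_{t\ge0}$, measurable with respect to $\mathcal G\vee\sigma(U,\beta)$, with the following properties.*

*(a) Given $\mathcal G$, the process $U+\beta_t-\Delta(t)$ has the law of $\mu+\Gamma^{1/2}\xi'+\beta'_t$, where $(\xi',\beta')$ is a standard pair.*

*(b) For $r\ge2$, $\ \|\sup_t|\Delta(t)|\|_r\le C_{d,r}\|U\|_r$.*

*(c) For each $t>0$, $\ \mathbb P\big(|\Delta(t)|>C_dK^2\rho^3/t\big)\le e^{-K^2}$.*

**Proof.** The construction is explicit and measurable in the conditional law $\nu$ of $U$. We may therefore condition on $\mathcal G$ and assume it trivial.

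Put $Z_u=U+\beta_u$ and $b_u=\sqrt u/K$. The $\sigma$-fields
$$\mathcal H_u=\sigma(Z_v:v\ge u)\vee\sigma\big(U\mathbf 1_{\{|U|>b_u\}}\big)$$
decrease in $u$. Let $\widehat U_u=\mathbb E[U|\mathcal H_u]$. If $|U|>b_u$, then $\widehat U_u=U$. Otherwise Bayes' formula gives
$$\widehat U_u=\frac{\int xL_u(x)\,\nu(dx)}{\int L_u(x)\,\nu(dx)},\qquad L_u(x)=\mathbf 1_{\{|x|\le b_u\}}\exp\Big(\frac{\langle x,Z_u\rangle}u-\frac{|x|^2}{2u}\Big). \tag{3}$$
This version of the reverse martingale $\widehat U$ is right-continuous. Define
$$g_u=\mu+\Gamma(\Gamma+u)^{-1}(Z_u-\mu),$$
$$\Delta(t)=(\Gamma+t)\int_t^\infty(\Gamma+u)^{-1}(\widehat U_u-g_u)\frac{du}u. \tag{4}$$

*Proof of (b), and convergence of (4).* Work with one coordinate in an eigenbasis of $\Gamma$, with eigenvalue $\lambda$. If $\lambda=0$, that coordinate of $\widehat U-g$ vanishes. Otherwise, for all $t\ge0$,
$$|\Delta(t)|\le\int_0^\lambda|\widehat U_u-g_u|\frac{du}u+2\sup_u|\widehat U_u-g_u|.$$
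Doob's inequality controls $\sup|\widehat U_u|$. Also
$$\sup_u|g_u|\le|U|+2|\mu|+\sup_u\frac{\lambda|\beta_u|}{\lambda+u}.$$
By Brownian scaling, the last term has $L^r$ norm $C_r\sqrt\lambda$, and $\sqrt\lambda\le\|U\|_r$. For the integral, use
$$\widehat U_u-g_u=-\mathbb E[\beta_u|\mathcal H_u]+\frac u{\lambda+u}(Z_u-\mu).$$
For $u\le\lambda$, its $L^r$ norm is at most $C(\sqrt u+u\|U\|_r/\lambda)$. Integrating against $du/u$ proves (b). It also shows that $\Delta$ is well defined and continuous on $[0,\infty)$.

*Proof of (a).* By time inversion, $y_s:=sZ_{1/s}=sU+\widetilde\beta_s$, where $\widetilde\beta$ is a standard Brownian motion independent of $U$. The process $y$ is adapted to the increasing filtration $(\mathcal H_{1/s})$, and $\mathcal H_{1/s}\subset\sigma(U,\widetilde\beta_v:v\le s)$. Hence
$$w_s=y_s-\int_0^s\widehat U_{1/v}\,dv$$
is a continuous martingale with quadratic variation $sI$. By Lévy's theorem it is a standard Brownian motion.

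Let
$$x_s=(I+s\Gamma)^{-1}(y_s-s\mu)=(\Gamma+1/s)^{-1}(Z_{1/s}-\mu).$$
Then $x_0=0$ and $g_{1/s}=\mu+\Gamma x_s$, so
$$dx_s=(I+s\Gamma)^{-1}\big(dw_s+(\widehat U_{1/s}-g_{1/s})\,ds\big).$$
Integrate up to $1/t$, multiply by $\Gamma+t$, and substitute $u=1/s$ in the drift. This gives
$$Z_t-\Delta(t)=\mu+(\Gamma+t)\int_0^{1/t}(I+s\Gamma)^{-1}dw_s .$$
This process is Gaussian with mean $\mu$. Its covariance at times $0<t\le t'$ is
$$(\Gamma+t)(\Gamma+t')\int_0^{1/t'}(I+s\Gamma)^{-2}ds=\Gamma+t.$$
Together with continuity at $0$, this proves (a).

*Proof of (c).* Let $z_u=|\beta_u|/(K\sqrt u)$. We claim that
$$|\widehat U_u-g_u|\le Ce^{4z_u}\rho^3/b_u^2. \tag{5}$$
Fix $u$ and drop it from the notation. We have $|\mu|\le\rho$, $|U-\mu|\le\rho$, $|\Gamma|\le\rho^2$, $u\ge b^2$ and $|\beta_u|/u=z/b$.

If $b\le2\rho$, then $|\widehat U|\le2\rho$ and $|g|\le2\rho+\rho^2z/b$. These bounds imply (5).

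Suppose $b>2\rho$. Then (3) applies, and $\nu(|x|>b)\le1/8$. The vector $q=Z_u/u$ satisfies $|q|\le(1+z)/b$. For $|x|\le b$ we have $|\log L(x)|\le(z+3/2)|x|/b$. Taylor's formula for $|x|\le b$, and $L(x)=0$ for $|x|>b$, give
$$|L(x)-1-\langle x,q\rangle|\le Ce^{2z}|x|^2/b^2\qquad(x\in\mathbb R^d).$$
Consequently
$$\int L\,d\nu\ge ce^{-z},\qquad \int L\,d\nu=1+O(e^{2z}\rho/b),$$
$$\int(x-\mu)L\,d\nu=\Gamma q+O(e^{2z}\rho^3/b^2).$$
It follows that $\widehat U=\mu+\Gamma q+O(e^{4z}\rho^3/b^2)$. On the other hand,
$$g=\mu+\Gamma q-\Gamma(\Gamma+u)^{-1}(\Gamma q+\mu)=\mu+\Gamma q+O\big((1+z)\rho^3/b^2\big).$$
This proves (5).

Since $|(\Gamma+t)(\Gamma+u)^{-1}|\le1$ for $u\ge t$, we obtain
$$|\Delta(t)|\le CK^2\rho^3\int_t^\infty e^{4z_u}u^{-2}\,du.$$
For a standard normal vector $\xi$, we have $\|e^{4z_u}\|_{K^2}=(\mathbb Ee^{4K|\xi|})^{1/K^2}\le C_d$. The last integral therefore has $L^{K^2}$ norm at most $C_d/t$. Markov's inequality gives (c). ∎

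## 3. Replacing all increments

Let $N\ge2$ and $A\ge1$. Let $(\mathcal F_k)_{k\ge-1}$ be a filtration, with conditional expectations $\mathbb E_k$ and conditional covariances $\operatorname{Cov}_k$. Let $Y_1,\dots,Y_{N+2}$ be adapted vectors with $|Y_k|\le A$. Define
$$J_k=Y_{k+2}Y_{k+2}^{\mathsf T}+Y_{k+1}Y_{k+2}^{\mathsf T}+Y_{k+2}Y_{k+1}^{\mathsf T},$$
$$V_k=|Y_k|^3+|Y_{k+1}|^3+|Y_{k+2}|^3,$$
$$\eta=\sum_{k=1}^N\Big(A\,\mathbb E|\mathbb E_kY_{k+2}|+\mathbb E|\mathbb E_{k-1}J_k-I|\Big).$$
Each conditional expectation in $\eta$ is taken across a gap of one full step.

**Proposition 5.** *There is a standard Brownian motion $B$, independent of $\mathcal F_0$ and measurable with respect to $\mathcal F_N$ and fresh randomness, such that $\mathcal E=\max_{j\le N}|Y_1+\dots+Y_j-B_j|$ satisfies the following bounds.*

*(i) With $C=C(d)$,*
$$\mathbb P\big(\mathcal E>CA^3(\log N)^{7/2}\big)\le C(\eta+1/N).$$

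*(ii) If $\delta>0$, $r\ge2$ and $A\ge N^\delta$, then with $C=C(d,\delta,r)$,*
$$\mathbb P(\mathcal E>CA)\le C\Big(\eta+\frac1N+A^{-r}\sum_{k=1}^{N+2}\mathbb E|Y_k|^r\Big)+\mathbb P\Big(\max_{k\le N}\mathbb E_{k-2}V_k>AN^{-\delta}\Big).$$

**Proof.** *Construction.* Put $K=2\sqrt{\log N}$ and
$$h_k=\mathbb E_k(Y_{k+1}+Y_{k+2}),\qquad v_k=\operatorname{Cov}_k(Y_{k+1}+Y_{k+2}).$$
For $k=N,N-1,\dots,0$ we construct a standard pair $(\xi_k,\beta^k)$ independent of $\mathcal F_k$, and write
$$Z^k_t=h_k+v_k^{1/2}\xi_k+\beta^k_t .$$
For $k=N$, use fresh randomness.

Given the pair at stage $k\ge1$, apply Lemma 4 with $\mathcal G=\mathcal F_{k-1}$, $U=U_k:=Y_k+Z_0^k$ and $\beta=\beta^k$. Denote the resulting objects by $\mu_k,\Gamma_k,\rho_k,\Delta_k$. By the law of total covariance,
$$\mu_k=h_{k-1}+\mathbb E_{k-1}Y_{k+2},\qquad \Gamma_k=\operatorname{Cov}_{k-1}(Y_k+Y_{k+1}+Y_{k+2}).$$
Expanding the covariance, and conditioning on $\mathcal F_k$ in the products of $Y_k$ with $Y_{k+2}$, gives
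$$|\Gamma_k-v_{k-1}-\mathbb E_{k-1}J_k|\le CA\,\mathbb E_{k-1}|\mathbb E_kY_{k+2}|. \tag{6}$$

By Lemma 4(a), we can write
$$Y_k+Z_t^k-\Delta_k(t)=\mu_k+\Gamma_k^{1/2}\xi'+\beta'_t$$
with $(\xi',\beta')$ a standard pair independent of $\mathcal F_{k-1}$. Fresh randomness supplies the component of $\xi'$ in $\ker\Gamma_k$.

Now consider the process $h_{k-1}+(v_{k-1}+I)^{1/2}\xi'+\beta'_t$. Given $\mathcal F_{k-1}$, it has exactly the law required of $(Z^{k-1}_{t+1})_{t\ge0}$. Sample $(\xi_{k-1},\beta^{k-1})$ from the conditional law of a standard pair, given that $(Z^{k-1}_{t+1})_{t\ge0}$ equals this process. The result is a standard pair independent of $\mathcal F_{k-1}$, and
$$Y_k+Z^k_t-Z^{k-1}_{t+1}=\Delta_k(t)+e_k\qquad(t\ge0), \tag{7}$$
where
$$e_k=\mu_k-h_{k-1}+\big(\Gamma_k^{1/2}-(v_{k-1}+I)^{1/2}\big)\xi'.$$
For $\Gamma\succeq0$ and $\Gamma'\succeq I$ one has $|\Gamma^{1/2}-\Gamma'^{1/2}|\le C_d|\Gamma-\Gamma'|$. Thus (6) yields $\sum_k\mathbb E|e_k|\le C\eta$.

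Set $B=\beta^0$. Summing (7) over $1\le k<j$, with $t=j-k$, gives the basic identity
$$Y_1+\dots+Y_j-B_j=Y_j+Z_0^0-Z_1^{j-1}+\sum_{k<j}\big(\Delta_k(j-k)+e_k\big). \tag{8}$$

*Proof of (i).* By Lemma 4(c), Gaussian tail bounds and Markov's inequality, the following all hold outside an event of probability $C(\eta+1/N)$:

* $\sum_k|e_k|\le1$;
* $|\xi_k|+|\beta_1^k|\le CK$ for $0\le k\le N$;
* $|\Delta_k(t)|\le CK^2\rho_k^3/t$ for all integers $1\le k,t\le N$.

We have $|Y_k|+|h_k|+|v_k|^{1/2}\le C(\mathbb E_kV_k)^{1/3}$. Put $M_k=\mathbb E_kV_k+\mathbb E_{k-1}V_k$. On the good event, $\rho_k^3\le CK^3M_k$, and so
$$|\Delta_k(t)|\le CK^5M_k/t\qquad(1\le k,t\le N). \tag{9}$$
Now $M_k\le6A^3$, and the first three terms on the right of (8) are at most $CAK$. Summing (9) proves (i).

*Proof of (ii).* By Jensen's inequality, $\mathbb E|Z_0^k|^r\le C(\mathbb E|Y_{k+1}|^r+\mathbb E|Y_{k+2}|^r)$. By Lemma 4(b), after discarding a further event of probability $CA^{-r}\sum\mathbb E|Y_k|^r$, we may assume that $|Z_0^k|\le A$ and $\sup_t|\Delta_k(t)|\le A$ for every $k$. Since $K\le C_\delta A$, (8) and (9) give, for each $j$,
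$$|Y_1+\dots+Y_j-B_j|\le CA+A\sum_{k<j}\zeta_k,\qquad \zeta_k=\min\Big(1,\frac{CK^5M_k}{A(j-k)}\Big).$$

Fix $j$. The variable $\zeta_k\in[0,1]$ is $\mathcal F_k$-measurable. On the event $\Omega'=\{\max_k\mathbb E_{k-2}V_k\le AN^{-\delta}\}$,
$$\sum_{k<j}\mathbb E_{k-2}\zeta_k\le CK^5N^{-\delta}\log N\le CN^{-\delta/2}.$$
Choose $\lambda$ with $e^\lambda=N^{\delta/2}$. Convexity gives $\mathbb E_{k-2}e^{\lambda\zeta_k}\le\exp(e^\lambda\mathbb E_{k-2}\zeta_k)$. Hence, if $\sum'$ runs over the indices $k<j$ of one parity,
$$\mathbb E\exp\Big(\lambda{\sum}'\zeta_k-e^\lambda{\sum}'\mathbb E_{k-2}\zeta_k\Big)\le1.$$
Therefore $\mathbb P(\Omega'\cap\{\sum'\zeta_k>4/\delta\})\le CN^{-2}$. A union bound over both parities and all $j\le N$ proves (ii). ∎

**Gluing.** Let $(\mathcal G_i)$ be a filtration and let $n_1<n_2<\cdots$. Suppose that each $B^{(l)}$ is a standard Brownian motion that is independent of $\mathcal G_{n_l}$ and measurable with respect to $\mathcal G_{n_{l+1}}\vee\sigma(\theta_l)$. Here the $\theta_l$ are independent of each other and of $\mathcal G_\infty$.

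Then $B^{(l)}$ is independent of $\mathcal G_{n_l}\vee\sigma(\theta_1,\dots,\theta_{l-1})$, and hence of $B^{(1)},\dots,B^{(l-1)}$. Using $B^{(l)}$ for the increments on $[n_l,n_{l+1}]$, and fresh randomness on $[0,n_1]$, therefore defines a single Brownian motion.

## 4. Proof of Theorem 1

### 4.1. Classical estimates

We use three standard inequalities for real variables, all found in Rio's book [19], and apply them coordinatewise.

* *Rio's covariance inequality* [19, Theorem 1.1] gives $|\gamma_k|\le C\int_0^{\alpha(k)}Q^2$.
* *Davydov's inequality* [19, Chapter 1]: if $F$ and $F'$ are measurable with respect to a past and a future at distance at least $m$, and $1/s+1/s'\le1$, then
$$|\operatorname{Cov}(F,F')|\le C\alpha(m)^{1-1/s-1/s'}\|F\|_s\|F'\|_{s'}.$$
* *Rio's Fuk–Nagaev inequality* [19, Theorem 6.2]. Put $S_m^*=\max_{i\le m}|S_i|$, $\sigma_m^2=\sum_{i,j\le m}|\gamma_{i-j}|$ and $R(u)=Q(u)\,\#\{k\ge0:\alpha(k)>u\}$. For $x>0$ and $s\ge1$,
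$$\mathbb P(S_m^*\ge4x)\le4\Big(1+\frac{x^2}{s\sigma_m^2}\Big)^{-s/2}+\frac{4m}x\int_0^1Q\,\mathbf 1_{\{R>x/s\}}\,du.$$

We may assume that $X_0$ is not almost surely zero. Since $\int_0^\alpha Q^p\ge\alpha\int_0^1Q^p$ and $Q^2\le1+Q^p$, condition (1) implies $\sum_{k\ge1} k^{p-2}(\alpha(k)+|\gamma_k|)<\infty$. In particular, $\Sigma$ converges absolutely.

Let $\Lambda_m=\operatorname{Cov}(S_{2m})-\operatorname{Cov}(S_m)$. The coefficient of $\gamma_k$ in $\Lambda_m$ equals $m$ for $|k|\le m$ and lies in $[0,m]$ otherwise. Using also that $\alpha$ is nonincreasing, we get
$$\alpha(m)\le Cm^{1-p},\qquad |\Lambda_m/m-\Sigma|\le\sum_{|k|>m}|\gamma_k|\le Cm^{2-p}. \tag{10}$$

Condition (1) also gives $\int_0^1R^{p-1}Q<\infty$. By the Fuk–Nagaev inequality and Fubini's theorem, for each $s\ge1$ there is a function $\psi_s\ge0$ such that
$$\mathbb P(S_m^*>x)\le C_s(\sqrt m/x)^s+m\psi_s(x),\qquad \int_0^\infty x^{p-1}\psi_s(x)\,dx<\infty. \tag{11}$$
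Taking $s>p$ gives $\|S_m\|_p\le C\sqrt m$.

### 4.2. Blocks

Fix a small $\kappa>0$, depending only on $p$. Each smallness requirement below is a strict inequality between exponents that holds at $\kappa=0$. Fix $r>p$ with $r\kappa\ge2$.

Throughout this section, $n$ runs over large powers of $2$, and "summable" means summable over these $n$. Set
$$m=\lceil n^{2/p-2\kappa}\rceil,\qquad N=\lfloor n/m\rfloor,\qquad a=\varepsilon_nn^{1/p},$$
$$\Phi(y)=\min(y^2,y^r),\qquad \omega_n=N\,\mathbb E\Phi(S_m^*/a).$$

**Claim.** *One can choose $\varepsilon_n\to0$, with $1/\log n\le\varepsilon_n\le1$, so that $\omega_n$ is summable.*

First let $\varepsilon_n=\varepsilon$ be constant. By (11) with $s=r+1$, and because $y\Phi'(y)\le r\Phi(y)$,
$$\omega_n\le CN(\sqrt m/a)^r+rn\int_0^\infty\Phi(x/a)\psi_s(x)\frac{dx}x .$$
The first term is $O(1/n)$. Since $2<p<r$, summing two geometric series gives
$$\sum_nn\,\Phi\big(x/(\varepsilon n^{1/p})\big)\le C(x/\varepsilon)^p.$$
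So $\omega_n$ is summable for each fixed $\varepsilon$. By a diagonal choice, it remains summable when $\varepsilon_n\to0$ slowly enough. Increasing $\varepsilon_n$ only decreases $\omega_n$, and the claim follows.

Let $\mathcal G_i=\sigma(X_j:j\le i)$, and put
$$\mathcal F_k=\mathcal G_{n+km},\qquad W_k=S_{n+km}-S_{n+(k-1)m},$$
$$\overline W_k=W_k\mathbf 1_{\{|W_k|\le a\}}-\mathbb E\big[W_k\mathbf 1_{\{|W_k|\le a\}}\big].$$
The definition of $\omega_n$ gives
$$N\,\mathbb P(S_m^*>a)\le\omega_n,\qquad N\,\mathbb E\big[|W_1|\mathbf 1_{\{|W_1|>a\}}\big]\le a\omega_n, \tag{12}$$
$$N\,\mathbb E|W_1-\overline W_1|^2\le a^2\omega_n,\qquad N\,\mathbb E|\overline W_1|^r\le(2a)^r\omega_n. \tag{13}$$
By (12), outside an event of summable probability, $S$ moves by at most $a$ from the start of each of the $N+1$ blocks covering $(n,2n]$. In that case we also have $|\sum_{k\le j}(W_k-\overline W_k)|\le a\omega_n$ for all $j\le N$.

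Condition (1) is preserved by linear maps. By projecting onto the range and the kernel of $\Sigma$, it suffices to treat two cases: $\Sigma=I$, and $d=1$ with $\Sigma=0$.

### 4.3. The case $\Sigma=I$

Let $\overline\Lambda=\operatorname{Cov}(\overline W_1+\overline W_2)-\operatorname{Cov}(\overline W_1)$. By Cauchy–Schwarz and (13),
$$|\overline\Lambda-\Lambda_m|\le C\sqrt m\,a\sqrt{\omega_n/N}.$$
Since $\frac12+\frac2p(2-p)<\frac1p$, (10) gives, for small $\kappa$,
$$\sqrt n\,|\overline\Lambda/m-I|\le Ca\big(\sqrt{\omega_n}+n^{-\kappa}\big). \tag{14}$$
In particular, $\overline\Lambda/m\to I$. We apply Proposition 5(ii) with
$$Y_k=\overline\Lambda^{-1/2}\overline W_k,\qquad A=4a/\sqrt m,\qquad \delta=\tfrac\kappa2\min(1,p-2).$$
For large $n$ we have $|Y_k|\le A$ and $n^\kappa/\log n\le A\le4n^\kappa$, so $A\ge N^\delta$. We check that each term in the bound is summable.

* The term $1/N$ is summable, and $A^{-r}\sum_k\mathbb E|Y_k|^r\le C\omega_n$ by (13).
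* We have $\mathbb EY_k=0$ and $\mathbb EJ_k=I$. Mixing across a gap of length $m$ therefore gives $\eta\le CNA^2\alpha(m)$.
* Since $\|Y_k\|_p\le C$, we have $\mathbb EV_k\le CA^{\max(3-p,0)}$. By the choice of $\delta$, this gives $\mathbb EV_k+1\le AN^{-\delta}$ for large $n$. Thus
$$\mathbb P\Big(\max_{k\le N}\mathbb E_{k-2}V_k>AN^{-\delta}\Big)\le\sum_{k\le N}\mathbb E|\mathbb E_{k-2}V_k-\mathbb EV_k|\le CNA^3\alpha(m).$$

By (10),
$$NA^3\alpha(m)\le Cn^{1+3\kappa}m^{-p}\le Cn^{-1+(2p+3)\kappa},$$
which is summable for small $\kappa$. We obtain a Brownian motion $B$ such that, outside an event of summable probability,
$$\max_{j\le N}\Big|\sum_{k\le j}\overline W_k-\overline\Lambda^{1/2}B_j\Big|\le Ca.$$

Put $B^{(n)}_t=\sqrt m\,B_{t/m}$. By Doob's inequality and (14),
$$\mathbb P\Big(\max_{j\le N}|\overline\Lambda^{1/2}B_j-B^{(n)}_{jm}|>a\Big)\le C(\omega_n+n^{-2\kappa}).$$
The probability that $B^{(n)}$ moves by more than $a$ within one of the $N+1$ blocks is at most $CNe^{-cA^2}$. Combining these bounds with the observation after (13), we get
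$$\sum_n\mathbb P\Big(\max_{i\le n}|S_{n+i}-S_n-B_i^{(n)}|>C\varepsilon_nn^{1/p}\Big)<\infty. \tag{15}$$

Each $B^{(n)}$ is independent of $\mathcal G_n$ and is measurable with respect to $\mathcal G_{2n}$ and fresh randomness. Glue these motions together. By the Borel–Cantelli lemma, the error at time $i$ is almost surely at most
$$O(1)+C\sum_{n\le i}\varepsilon_nn^{1/p}=o(i^{1/p}),$$
where the sum is over powers of $2$.

### 4.4. The case $d=1$, $\Sigma=0$

We prove (15) with $B^{(n)}=0$. The variables $D_k=(\mathbb E_k-\mathbb E_{k-1})(W_k+W_{k+1})$ are stationary martingale differences, and
$$\sum_{k\le j}W_k=\sum_{k\le j}D_k+\sum_{k\le j}\mathbb E_{k-1}W_{k+1}+\mathbb E_0W_1-\mathbb E_jW_{j+1}. \tag{16}$$

The decomposition
$$W_1+W_2=\mathbb E_0(W_1+W_2)+D_1+(W_2-\mathbb E_1W_2)$$
is orthogonal. By stationarity,
$$\mathbb ED_1^2=\Lambda_m+\|\mathbb E_0W_1\|_2^2-\|\mathbb E_0(W_1+W_2)\|_2^2\le\Lambda_m+2|\mathbb E[W_2\,\mathbb E_0W_1]|.$$
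Davydov's inequality, (10) and $\|W_1\|_p\le C\sqrt m$ now give
$$N\,\mathbb ED_1^2\le Cn\,m^{-(p-1)(p-2)/p}\le Cn^{2/p-\kappa},$$
$$N\|\mathbb E_0W_2\|_1\le Cn\,m^{-1/2-(p-1)^2/p}\le C.$$
The final inequalities hold for small $\kappa$ because, for $p>2$,
$$1-\frac{2(p-1)(p-2)}{p^2}<\frac2p,\qquad 1-\frac1p-\frac{2(p-1)^2}{p^2}<0.$$
By Doob's and Markov's inequalities, both sums on the right of (16) are at most $a$ in absolute value for all $j\le N$, outside an event of summable probability.

Finally,
$$\max_{0\le j\le N}|\mathbb E_jW_{j+1}|\le a+\sum_{j=0}^N\mathbb E_j\big[|W_{j+1}|\mathbf 1_{\{|W_{j+1}|>a\}}\big].$$
By (12), the last sum exceeds $a$ with probability at most $2\omega_n$. This proves (15) and completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Condition (2) implies that $\gamma_k$ decays exponentially. After a linear change of variables, $\Sigma=I$. As in (10), $|\Lambda_m/m-I|\le Ce^{-cm}$.

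We first convert (2) into bounds on conditional expectations. Let $\vartheta_i$ be fresh independent variables, uniform on $[-1,1]^d$. Put
$$\widetilde X_i=X_i+i^{-4}\vartheta_i,\qquad \mathcal G_l=\sigma(\widetilde X_1,\dots,\widetilde X_l).$$
The partial sums of $X$ and $\widetilde X$ differ by $O(1)$.

Let $f$ be measurable with $|f|\le1$. Averaging $f(\widetilde X_1,\dots,\widetilde X_l)$ over the noise gives a function of $X_1,\dots,X_l$ that is $Cl^4$-Lipschitz in each argument. By (2) and duality, for $j\ge i>l$,
$$\mathbb E\big|\mathbb E[\widetilde X_i|\mathcal G_l]\big|+\mathbb E\big|\mathbb E[\widetilde X_i\widetilde X_j^{\mathsf T}|\mathcal G_l]-\gamma_{j-i}\big|\le Cl^Ce^{-c(i-l)}+Cl^{-8}. \tag{17}$$

Consider the interval $(n,n^2]$. Let $m=\lceil C_1\log n\rceil$, $N=\lfloor(n^2-n)/m\rfloor$, $\mathcal F_k=\mathcal G_{n+km}$, and
$$Y_k=m^{-1/2}\sum_{i=n+(k-1)m+1}^{n+km}\widetilde X_i .$$
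Then $|Y_k|\le A:=C\sqrt m$. For $C_1$ large enough, (17) and the bound on $\Lambda_m$ give
$$\eta\le CNm^2(n^Ce^{-cm}+n^{-8})\le C/n.$$

Apply Proposition 5(i), and rescale the Brownian motion as in Section 4.3. With probability at least $1-C/n$, the error at the ends of the blocks is at most
$$C\sqrt m\,A^3(\log N)^{7/2}\le C(\log n)^{11/2}.$$
Within a block, the partial sums move by at most $Cm$. With probability at least $1-C/n$, the Brownian motion moves by at most $C\log n$ within every block.

Glue along the points $n_l=2^{2^l}$ and apply the Borel–Cantelli lemma. The bounds $(\log n_l)^{11/2}$ grow geometrically in $l$, so their sum over $n_l\le i$ is $O((\log i)^{11/2})$. ∎

## 6. Proof of Corollary 3

We verify (2) by a thickening argument in the style of Margulis. Give $M$ the metric induced by a right-invariant Riemannian metric on $G$. Let $\sigma$ be the Hölder exponent of $\varphi$.

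Split the Lie algebra as $\mathfrak s\oplus\mathfrak u$, according to whether the eigenvalues of $d\tau$ have modulus less than $1$ or at least $1$. For $k\ge0$,
$$|d\tau^kv|\le Ce^{-ck}|v|\quad(v\in\mathfrak s),\qquad |d\tau^{-k}w|\le C(1+k)^C|w|\quad(w\in\mathfrak u).$$
Also $T^k(e^vx)=\exp(d\tau^kv)\,T^kx$ for all $k\in\mathbb Z$ and all $v$ in the Lie algebra. Therefore the function $F(x)=f(\varphi(T^{1-l}x),\dots,\varphi(x))$ in (2) satisfies
$$|F(e^wx)-F(x)|\le CLl^C|w|^\sigma\qquad(w\in\mathfrak u). \tag{18}$$
For a Hölder function $\psi$ and $v\in\mathfrak s$ with $|v|\le1$, invariance of Haar measure gives
$$\begin{aligned}\int F(e^vx)\psi(T^ix)\,dx&=\int F(x)\,\psi\big(\exp(-d\tau^iv)T^ix\big)\,dx\\&=\int F(x)\psi(T^ix)\,dx+O(e^{-ci}\|\psi\|_{C^\sigma}).\end{aligned} \tag{19}$$

Let $\chi_\epsilon$ be a standard mollifier of small radius $\epsilon$ on $\mathfrak s\oplus\mathfrak u$, and put
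$$F_\epsilon(x)=\int F(e^we^vx)\chi_\epsilon(v,w)\,dv\,dw.$$
The map $(v,w)\mapsto e^we^v$ is a local diffeomorphism at $0$. So $F_\epsilon$ is the convolution of $F$ with a smooth density on $G$, and $\|F_\epsilon\|_{C^1}\le C/\epsilon$. Moreover, $F_\epsilon$ and $F$ have the same mean. By (18), (19) and exponential mixing applied to $F_\epsilon$,
$$|\operatorname{Cov}(F,\psi\circ T^i)|\le C\|\psi\|_{C^\sigma}\big(Ll^C\epsilon^\sigma+e^{-ci}/\epsilon\big).$$
Take $\epsilon$ to be a small multiple of $e^{-ci/2}$. With a new $c>0$,
$$|\operatorname{Cov}(F,\psi\circ T^i)|\le CLl^Ce^{-ci}\|\psi\|_{C^\sigma}. \tag{20}$$

Applied to the coordinates of $\varphi$, this bounds the first term of (2). For the second term, fix a small $\theta>0$.

If $j-i\le\theta i$, the entries of $\varphi\,(\varphi\circ T^{j-i})^{\mathsf T}$ have Hölder norm at most $Ce^{C\theta i}$. For small $\theta$, (20) gives the required bound.

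If $j-i>\theta i$, regard $FX_i$ and $X_i$ as Lipschitz functions of the $l+i$ variables up to time $i$. Apply (20), shifted in time, across the gap $j-i$. Since $X_j$ is centered,
$$|\mathbb E[FX_iX_j^{\mathsf T}]|+|\mathbb E[X_iX_j^{\mathsf T}]|\le CL(l+i)^Ce^{-c\theta i}.$$
This proves (2), and Theorem 2 applies. ∎
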